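\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{DT}{Dimension Theorem}
\newtheorem*{CT}{Cubic Growth Theorem}
\newtheorem*{AM}{Milnor's Conjecture under Quadratic Decay}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title{Open Four-Manifolds with Non-negative Ricci Curvature
and Quadratic Curvature Decay Have Finite Topological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

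\begin{document}
\maketitle

\begin{abstract}
We show that a complete open $4$-manifold with $\Ric\ge0$ and $|K|\le C/r^2$
is diffeomorphic to the interior of a compact manifold with boundary.
The constant $C$ is arbitrary, and nothing is assumed about diameter growth,
volume growth or collapsing. The decay rate cannot be weakened.
The main step is to prove that all asymptotic cones of such a manifold have the same dimension.
It follows that Milnor's conjecture on fundamental groups, which is false for general
$4$-manifolds, is true for those with quadratic curvature decay.
\end{abstract}

\section{Introduction}

The oldest finiteness theorems for open manifolds concern surfaces, and are due to
Cohn-Vossen \cite{CV} in 1935 and Huber \cite{Hu} in 1957.
In 1972, Cheeger and Gromoll \cite{CG} showed in all dimensions that a complete open manifold
of non-negative sectional curvature has \emph{finite topological type}, that is,
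it is homeomorphic to the interior of a compact manifold with boundary.

In 1985, Abresch \cite{A} allowed a lower bound $K\ge-\kappa(r)$, where $r$ is the distance
from a base point and $\kappa$ is non-increasing with $\int^\infty t\kappa(t)\,dt<\infty$.
Kondo and Tanaka \cite{KT,TK} later needed only a lower bound on the radial curvature,
given by a suitable model surface of finite total curvature.
These results cover the decay rate $r^{-2-\alpha}$ for each $\alpha>0$.
At the scale-invariant rate $r^{-2}$ they break down completely:
every open manifold has a complete metric with $|K|\le C/r^2$ (see \cite{LS}).

Non-negative Ricci curvature alone does not give finiteness either, even for Ricci-flat
$4$-manifolds \cite{AKL}. Beginning with Abresch and Gromoll \cite{AG} in 1990,
it has therefore been combined with bounds on sectional curvature.
Their theorem assumes small diameter growth, a condition whose restrictiveness
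was one motivation of \cite{KT}. The finiteness theorems at the quadratic rate in
\cite{SS,LS,Y} likewise make assumptions on the volume growth or on the asymptotic cones.

\bigskip

In dimension four we remove all such assumptions. Throughout, $(M,g)$ is a complete connected open
Riemannian $4$-manifold with base point $p$, $r=d(p,\cdot)$, and for some constant $C_0$
\begin{equation}\label{H}
\Ric\ge0,\qquad |K|\le \frac{C_0}{r^2}.
\end{equation}

\begin{MT}[Theorem \ref{main}]
If $M$ satisfies \eqref{H}, then $M$ is diffeomorphic to the interior of a compact manifold with boundary.
\end{MT}

The constant $C_0$ cannot be replaced by any function of $r$ which tends to infinity
(Example \ref{sharp}). The proof uses the dimension and the upper curvature bound in an essential way,
and we claim nothing without them. For higher-dimensional examples of infinite type
with $\Ric>0$ and $K\ge -C/r^2$, see \cite{JY}.

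An \emph{asymptotic cone} of $M$ is a pointed Gromov--Hausdorff limit of $(t_i^{-1}M,p)$
with $t_i\to\infty$. We call its base point the vertex, although it need not be a metric cone.
Write $V(t)=\vol B_t(p)$. When $V(t)$ is comparable to $t^4$, Main Theorem is a known consequence
of \cite{CC}. The difficulty is the collapsed case, where the collapsing directions
could change from scale to scale. We show that this does not happen.

\begin{DT}[Theorem \ref{dim}]
If $M$ satisfies \eqref{H}, then all of its asymptotic cones have the same dimension.
\end{DT}

\begin{CT}[Theorem \ref{cubic}]
If this dimension is three, then $V(t)$ is comparable to $t^3$, and each asymptotic cone
is covered by the rays from its vertex.
\end{CT}

\begin{example}
The manifolds $\R^k\times T^{4-k}$ realize all dimensions $k=1,\dots,4$.
The dimension is not determined by the volume growth.
The quotient of $\R^4$ by a screw motion with an angle outside $\pi\mathbb{Q}$ has cubic volume growth,
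but its asymptotic cone is a half-plane.
\end{example}

Ends with faster than quadratic curvature decay are analyzed in \cite{PT,CL}.
For Ricci-flat metrics the asymptotic geometry is studied in much finer detail
in \cite{Mn,GI}. Our concern is the inequality $\Ric\ge0$, under which the metric
satisfies no elliptic equation.

\bigskip

Milnor \cite{Mi} conjectured that $\Ric\ge0$ forces the fundamental group to be finitely generated.
Kondo and Tanaka obtained finite generation at the rate $r^{-2-\alpha}$ as a partial answer \cite[Section 5]{KT}.
Bru\`e, Naber and Semola \cite{BNS1,BNS2} disproved the conjecture, and their six-dimensional
examples have $|K|\le C_\alpha r^{-2+\alpha}$. Wu and Yan \cite{WY} have now disproved it in dimension four.
It does hold in that dimension if the universal cover has Euclidean volume growth \cite{HH}.
Main Theorem settles the four-dimensional case at the rate $r^{-2}$.

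\begin{AM}[Theorem \ref{milnor}]
If $M$ satisfies \eqref{H}, then $\pi_1(M)$ is finitely presented.
\end{AM}

Section 2 deduces Main Theorem from the later results.
Section 3 recalls the collapsing theory and constructs invariant metrics whose Ricci curvature is
non-negative up to a power of the size of the orbits. Such a rate is needed because the errors must be
summed over infinitely many scales.
Section 4 proves Dimension Theorem and treats two-dimensional cones.
Section 5 proves Cubic Growth Theorem.
Section 6 contains the application and the example showing sharpness.

We put $A(s,t)=\{s\le r\le t\}$ and $A(t)=A(t,2t)$. Constants $c,C$, and those implicit in
$\lesssim$ and $\approx$, depend only on $M$ unless indicated.
In particular, they never depend on the interval of scales under consideration.

\section{Proof of Main Theorem}

Let $\Omega$ be the compact set of asymptotic cones of $M$. It is invariant under rescaling.
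Away from its vertex, a cone is locally a limit of manifolds with bounded curvature.
It therefore has an integer local dimension, which is constant by \cite{CN}.
Let $\Omega_k$ consist of the cones of dimension $k$. The dimension is lower semicontinuous on $\Omega$.
By \cite{Co}, either $V(t)\approx t^4$ and $\Omega=\Omega_4$, or $V(t)=o(t^4)$ and $\Omega_4=\emptyset$.

Following Grove and Shiohama \cite{GS}, a point $x\ne p$ is \emph{critical} if each direction at $x$
makes an angle at most $\pi/2$ with some minimal geodesic to $p$.
If the critical points form a bounded set, the flow of a gradient-like vector field for $r$
shows that $M$ is the interior of a compact smooth manifold with boundary.

We now assume Proposition \ref{CFG} and Theorems \ref{dim}, \ref{two} and \ref{cubic}.

\begin{theorem}\label{main}
If $M$ satisfies \eqref{H}, then $M$ is diffeomorphic to the interior of a compact manifold with boundary.
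\end{theorem}

\begin{proof}
By Theorem \ref{dim}, $\Omega=\Omega_k$ for one $k$.

If $k=1$, Proposition \ref{CFG} gives a structure outside a compact set whose orbit space is a $1$-manifold.
Each end of $M$, of which there are at most two, is then a fiber bundle over a half-line with compact fiber.
Hence it is a product. If $k=2$, the assertion is Theorem \ref{two}.

If $k=3$ or $k=4$, every cone is covered by rays from its vertex, by Theorem \ref{cubic} or by \cite{CC}.
We conclude in the usual way (cf.\ \cite{Y}).
Suppose that $x_i$ are critical points with $t_i=r(x_i)\to\infty$, and fix a small $\delta>0$.
There are points $z_i$ with $d(x_i,z_i)=\delta t_i$ and $r(z_i)=(1+\delta-o(1))t_i$.
Some minimal geodesic from $x_i$ to $p$ makes an angle at most $\pi/2$ with a minimal geodesic to $z_i$.
Let $q_i$ be its point at distance $\delta t_i$ from $x_i$.
The triangle inequality gives $d(q_i,z_i)\ge(2\delta-o(1))t_i$.
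The Toponogov comparison theorem gives $d(q_i,z_i)\le\frac32\delta t_i$
if $\delta$ is small in terms of $C_0$. This is a contradiction.
\end{proof}

From now on we assume that $V(t)=o(t^4)$.

\section{Collapsed Annuli and Invariant Metrics}

\subsection{Nilpotent Structures}

Let $\cK\subset\Omega_k$ be compact and invariant under rescaling.
An interval $[a,b]$, with $b\le\infty$, is an \emph{$\ve$-range for $\cK$} if $a\ge1/\ve$ and
$(t^{-1}M,p)$ is within pointed Gromov--Hausdorff distance $\ve$ of $\cK$ for all $t$ in the interval.

We use the theory of Fukaya \cite{Fu} and Cheeger--Fukaya--Gromov \cite{CFG} in the following form.
Recall that a pure N-structure is given by actions of a fixed nilpotent Lie algebra on local covers,
and that it lifts to a fibration of the frame bundle.

\begin{proposition}\label{CFG}
There is $\ve_0>0$ such that, for each $\ve_0$-range $[a,b]$ for $\cK$,
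a neighborhood $U$ of $A(a,b)$ carries a pure N-structure with the following properties.
\begin{enumerate}
\item[\rm(i)] The principal orbits have dimension $4-k$, and no orbit is a point.
Let $t\lambda(t)$ be the largest diameter of an orbit meeting $A(t)$.
Then $\lambda(t)$ tends to zero with the distance from $t^{-1}M$ to $\cK$.
The lifted orbits in the frame bundle of $t^{-1}M$ have diameter $\lesssim\lambda(t)$.
\item[\rm(ii)] There is an invariant metric $h_*$ such that, on local covers of injectivity radius
at least $c$, both $h_*$ and the action have uniformly bounded derivatives of each order.
Near $A(t)$, the metric $t^{-2}g$ is uniformly equivalent to $h_*$ and is bounded in $C^{1,1/2}$
with respect to it.
\item[\rm(iii)] The orbit space $B$ of $U$ has bounded geometry at each scale.
That is, after rescaling by $t^{-1}$, the local actions near $A(t)$ belong to a compact family,
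their quotients have $k$-dimensional volume $\approx1$, and they have a bounded number of strata.
\end{enumerate}
\end{proposition}

Let us indicate how the statement is read off from those papers.
Choose a smooth $\varrho\approx1+r$ with $|\nabla\varrho|+\varrho|\nabla^2\varrho|\lesssim1$ \cite{CGv}.
Then $h=\varrho^{-2}g$ is complete with bounded curvature.
Let $h(\tau)$, $0\le\tau\le\tau_0$, be its Ricci flow. By Shi's estimates \cite{Sh},
the connection of $h(\tau)$ differs from that of $h$ by $O(\sqrt\tau)$, and it differs from that of
$h(\tau_0)$ by a tensor whose derivative is $O(1+|\log\tau|)$.
Thus $h$ is bounded in $C^{1,1/2}$ relative to $h(\tau_0)$.
One applies the construction of \cite{CFG} to $h(\tau_0)$, all of whose curvature derivatives are bounded.
The limits of the frame bundles over annuli are manifolds of dimension $k+6$ \cite{Fu}.
They are uniformly non-collapsed because $\cK$ is compact.
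For small $\ve_0$, only the fibrations over these manifolds enter the construction,
so the structure is pure and the bounds are uniform.

\subsection{Smoothing with a Rate}

\begin{lemma}[Smoothing Lemma]\label{smooth}
Suppose that a pure structure satisfies {\rm(ii)}, and that its lifted orbits at scale $t$ have
diameter $\lesssim\lambda(t)$, where $\lambda$ is small and varies by a bounded factor on each dyadic interval.
Then there is a smooth invariant metric $g'$, with the same type of $C^{1,1/2}$ bound as $g$, such that
\[
|g'-g|_g\lesssim\lambda^{1/3},\qquad
\Ric(g')\ge-\frac{\eta}{r^2},\qquad \eta=C\lambda(r)^{1/6}.
\]
\end{lemma}

\begin{proof}
Work at one scale, rescaled to $t=1$. Let $\bar g$ be the average of $g$ over the orbits.
On a local cover, $g$ is invariant under a lattice of the nilpotent group,
and this lattice has a fundamental domain within $O(\lambda)$ of the identity.
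Hence $|\bar g-g|\lesssim\lambda$, and $\bar g$ is bounded in $C^{1,1/2}$.

Let $S_s$ denote mollification of tensors at scale $s$ by a radial kernel $\phi_s\ge0$,
using the exponential map and parallel transport of $h_*$. It preserves invariance. We claim that
\begin{equation}\label{comm}
\Ric(S_sg)\ge-Cs^{1/2}.
\end{equation}
This is a commutator estimate of Friedrichs type (cf.\ \cite{Gr}).
In normal coordinates of $h_*$, the $2$-jet of $S_sg$ at the origin differs by $O(s)$ from that of
the convolution $g*\phi_s$. The Ricci tensor has the form
$\partial(a(g)\partial g)+b(g)\partial g\,\partial g$.
Integrate it against $\phi_s$, integrate by parts, and use
$\partial g(y)=\partial g(0)+O(|y|^{1/2})$. The result is
\[
a(g(0))\,\partial^2(g*\phi_s)(0)+(a'+b)(g(0))\,\partial g(0)\,\partial g(0)+O(s^{1/2}).
\]
The tensor $\Ric(g*\phi_s)(0)$ has the same expansion. Since $\Ric(g)\ge0$, we obtain \eqref{comm}.

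Next, $\|S_s\bar g-S_sg\|_{C^2}\lesssim\lambda/s^2$.
With $s=\lambda^{1/3}$, the invariant metric $S_s\bar g$ therefore has $\Ric\ge-Cs^{1/2}$.

The metrics obtained at adjacent scales differ by $O(s^{3/2})$ in $C^0$ and by $O(s^{1/2})$ in $C^1$,
and their second derivatives are $O(s^{-1/2})$. Glue them by an invariant partition of unity.
The Ricci tensor of the result is the corresponding convex combination of Ricci tensors, up to $O(s^{1/2})$.
\end{proof}

Give $B$ the quotient metric $g_B$ of $g'$, and let $w$ be the volume of the principal orbits.
We use two standard consequences of the Riemannian submersion formulas.
In both, a term quadratic in the curvature of the bundle has been dropped, as its sign permits.
If the orbits are flat $2$-tori with Gram matrix $G$, then tracing the Ricci tensor over the horizontal plane gives
\begin{equation}\label{KK2}
2K_B-\Delta\log w\ \ge\ \tfrac14|G^{-1}dG|^2-\frac{2\eta}{r^2}.
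\end{equation}
If the orbits are circles, the formula for the scalar curvature gives
\begin{equation}\label{KK3}
\Scal_B-\frac{2\Delta w}{w}\ \ge\ -\frac{4\eta}{r^2}.
\end{equation}

\section{Dimension Theorem}

Suppose that $\cK$ is as in Section 3, with $\emptyset\ne\cK\ne\Omega$.
The distance from $t^{-1}M$ to $\cK$ is continuous in $t$.
For each small $\ve$, there are thus $\ve$-ranges $[a_i,b_i]$ with $a_i\to\infty$
such that this distance tends to $0$ at $a_i$ and equals $\ve$ at $b_i$.
We call them an \emph{exit sequence}. Along it, $\lambda(a_i)\to0$ and $b_i/a_i\to\infty$.
We shall prove that exit sequences do not exist.

\subsection{One-Dimensional Cones}

\begin{proposition}\label{one}
If $\Omega_1\ne\emptyset$, then $\Omega=\Omega_1$.
\end{proposition}

\begin{proof}
Otherwise, take an exit sequence $[a,b]$ for the compact set $\Omega_1$; we omit the index.
A ray from $p$ crosses an interval of principal orbits.
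After passing to a cover of bounded degree, their union is a product $N\times I$,
where $N$ is a $3$-torus or a Heisenberg nilmanifold.
On it, $g'=dt^2+G(t)$ with $G(t)$ left-invariant and $t\approx r$. We again write $I=[a,b]$.

\smallskip
\emph{Step 1: a bound on the distortion of the orbits.}
Let $P$ be $t$ times the shape operator of the orbits, and let $H=\tr P$. Both are bounded.
A dot denotes the derivative in $x=\log t$. The orbits have non-positive scalar curvature.
The radial Ricci curvature and the tangential trace of the Ricci tensor therefore give
\[
\dot H\le H-|P|^2+C\eta,\qquad \dot H\le H-H^2+C\eta .
\]
Add these inequalities and use $2H-H^2\le1$. We get
\begin{equation}\label{Pbound}
\int_{x_1}^{x_2}|P|^2\,dx\le(1+\delta)(x_2-x_1)+C,
\end{equation}
where $\delta>0$ is as small as we like when $\ve$ is small.

\smallskip
\emph{Step 2: only one direction can keep its relative size.}
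Put $\ell(t)=1/\min t|\xi|_t$, where $\xi$ runs over the non-zero closed left-invariant $1$-forms
on $N$ with integral periods. Then $\ell(t)\approx\diam(N,G(t))/t$.
Let $\ell$ attain its minimum $m$ at $a'$. Along the exit sequence, $m\to0$.

Fix $t\ge a'$ and put $L=\log(t/a')$. There is a primitive $\xi$ with
\begin{equation}\label{short}
t|\xi|_t\le1/m .
\end{equation}
Any such $\xi$ also has $a'|\xi|_{a'}\ge1/m$.
Let $e$ be the unit vector dual to $\xi$, and put $q=P(e,e)=-\frac{d}{dx}\log|\xi|$.
Integrating from $a'$ to $t$, we find $\int q\ge L$, and hence $\int q^2\ge L$.
If $P_0$ is the restriction of the form $P$ to $\ker\xi$, then \eqref{Pbound} yields
\[
\int|P_0|^2\le\delta L+C,\qquad \int q\le(1+\delta)L+C.
\]
The second inequality gives $a'|\xi|_{a'}\lesssim e^{\delta L}/m$.

The form $\xi$ fibers $N$ over a circle. The fibers are flat tori of intrinsic diameter
$\lesssim(\diam N)^2|\xi|$. Indeed, $\pi_1(N)$ is generated by loops $\gamma_i$ of length at most $3\diam N$,
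and the elements $\gamma_i^{\xi(\gamma_j)}\gamma_j^{-\xi(\gamma_i)}$, together with the short central circle
in the Heisenberg case, generate a subgroup of finite index in the kernel.
At $a'$, the fibers thus have diameter $\lesssim ma'e^{\delta L}$.
Between $a'$ and $t$, their lengths grow by a factor at most $\exp\sqrt{L(\delta L+C)}$. Consequently
\begin{equation}\label{fib}
t^{-1}\,\diam(\text{fiber of $\xi$ at }t)\lesssim m\,e^{-L/2}.
\end{equation}

An integral form independent of $\xi$ is non-zero on these fibers.
By \eqref{fib}, it violates \eqref{short} once $L\ge L_0$, for a constant $L_0$.
So for $t\ge a''=e^{L_0}a'$, the form $\xi$ is unique up to sign, and by continuity it does not depend on $t$.
In particular, $\ell(t)=1/(t|\xi|_t)$ there. Also $\ell\lesssim m$ on $[a',a'']$.

\smallskip
\emph{Step 3: the remaining direction cannot open.}
We claim that $\ell(b)\to0$. This is clear if $b/a''$ is bounded above, so assume that it is large.
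Apply Lemma \ref{smooth} to $g$ and to the structure formed by the fibers of $\xi$ over $[a'',b]$.
Its orbit space is a cylinder, to which we give the metric $\hat g=w\,g_B$.
By \eqref{KK2} and \eqref{fib},
\[
\int\hat K_-\,d\hat A\lesssim m^{1/6}.
\]
Put $\rho(t)=t\sqrt{w(t)}$, where $w(t)$ is the area of the fibers in $G(t)$.
Since $|\frac{d}{dx}\log w|\le\sqrt2\,|P|$, inequality \eqref{Pbound} gives
$\rho(t)/\rho(s)\gtrsim(t/s)^{1/4}$ for $s\le t$.
The level $t$ is therefore within $\hat g$-distance $C\rho(t)$ of the inner boundary circle.
If $t\le b/C$, shortest curves to that circle stay away from the outer boundary.

The inner circle has $\hat g$-length $\lesssim m\rho(a'')$ and total absolute geodesic curvature $\lesssim m$.
Integrate the Jacobi inequality $f''\le\hat K_-f$ along its normal geodesics up to the cut locus,
as in Fiala's inequality \cite{Fi}. The area within distance $s$ of the circle is then
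$\lesssim s\,m\rho(a'')+s^2m^{1/6}$.
The part between the levels $t/2$ and $t$ has area $\approx\ell(t)\rho(t)^2$.
Hence $\ell(t)\lesssim m^{1/6}$ for $t=b/C$, and the claim follows.

A limit of $b^{-1}M$ now contains a one-dimensional open set, so it lies in $\Omega_1$.
This contradicts the definition of an exit sequence.
\end{proof}

From now on we assume that $\Omega_1=\emptyset$. Then $\Omega_2$ is compact.

\begin{lemma}\label{conn}
For large $t$, any two points of $A(t)$ can be joined in $A(t/C,Ct)$ by a curve of length at most $Ct$.
In particular, $M$ has one end.
\end{lemma}

\begin{proof}
By compactness of $\Omega$, it suffices to show that the vertex of a cone never disconnects it.
If it does, a tangent cone at the vertex contains a line and is again disconnected by its base point.
By the splitting theorem \cite{CC}, that tangent cone is $\R$. It belongs to $\Omega$, which is a contradiction.
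\end{proof}

\subsection{Two-Dimensional Cones}

In this subsection $M$ is oriented, unless stated otherwise.
We fix an $\ve$-range $[a,b]$ for $\Omega_2$, with $\ve$ small.

The principal orbits are flat tori, and $B$ is a surface with boundary.
The slice representations give the following singular strata.
\begin{itemize}
\item Isolated \emph{cone points} in the interior.
\item \emph{Mirrors}, which are boundary arcs with a reflection as local group.
They may contain \emph{corners} with dihedral local group.
The reflection acts on the lattice $H_1(T^2;\Z)$ by an involution $\sigma$ of determinant $-1$.
The involution does not change at a corner, because the rotations there act freely on the torus,
hence by translations.
\item \emph{Axes}, which are boundary arcs over which a circle subgroup has fixed points.
The circle is a primitive class $v$ in the lattice.
At scale $t$, and at distance $\gtrsim t$ from the axis, $|v|\approx t$. An axis may end on a mirror.
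\end{itemize}
At points of scale $t$ and at distance $\gtrsim t$ from the axes, we have $|G^{-1}dG|\lesssim1/t$ and
\begin{equation}\label{lam}
w\approx V(t)/t^2,\qquad \lambda(t)\approx 1/\min t|\xi|,
\end{equation}
where $\xi$ runs over the non-zero elements of the dual lattice.

The next lemma is a volume count in the style of Milnor \cite{Mi} and Anderson \cite{An}.

\begin{lemma}\label{count}
Let $Ca\le R\le b$, let $D\supset B_R(p)$ be a domain, and let $\varphi$ be a homomorphism from $\pi_1(D)$
to an abelian group which is trivial on the principal orbits in $A(R/100)$.
Then the image of $\pi_1(B_{R/C}(p))$ has at most $C$ elements.
\end{lemma}

\begin{proof}
Some ball $B_{cR}(x)\subset A(R/100)$ lies in the product of a principal orbit and a disc.
It lifts isometrically to the cover defined by $\varphi$.
Distinct values of $\varphi$ on loops at $p$ of length at most $R/100$ give disjoint lifts inside one ball
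of radius $R/10$. By the Bishop--Gromov inequality, there are at most $C'$ such values.

The image of $\pi_1(B_s(p))$ is generated by loops of length at most $3s$.
Word balls in a group grow strictly until they exhaust it.
So the image has at most $C'$ elements when $3s(C'+1)\le R/100$.
\end{proof}

\begin{lemma}\label{shape}
The range $[a,b]$ can be divided into at most $C$ intervals of the following kinds.
Either the ratio of the endpoints is at most $C$, or the part of $B$ over the interval is a cylinder or a strip
without cone points. Each side of such a strip is entirely an axis or entirely a mirror.
\end{lemma}

\begin{proof}
Put $t_j=C_1^{j+1}a$ with $C_1$ large. By Proposition \ref{CFG} and Lemma \ref{conn}, there are compact connected
invariant domains $D_j$ with connected complement, such that $B_{t_j}(p)\subset D_j\subset B_{Ct_j}(p)$
and $D_{j+1}\setminus D_j$ is connected.
We may arrange that the image $F_j\subset B$ of $\partial D_j$ consists of a bounded number of arcs and circles,
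with bounded rescaled length and curvature.
Let $J$ be the last index in the range, or any large index if $b=\infty$.

Consider three kinds of homomorphisms on $\pi_1(D_J)$:
\begin{itemize}
\item[(a)] the integral intersection number with a co-oriented curve in $B$ which avoids $F_0$,
and which is closed or ends on $\partial B\cup F_J$;
\item[(b)] the intersection number modulo $m$ with an arc from a cone point of order $m$ to $F_J$;
\item[(c)] the intersection number modulo $2$ with the preimage of a maximal mirror which avoids $F_0$.
\end{itemize}
All of them vanish on the principal orbits. Apply Lemma \ref{count} to their product, and let $j\le J-C$.
Those of kind (a) vanish on $\pi_1(D_j)$.
Those of kinds (b) and (c) are independent, so the image of $D_j\setminus D_0$ meets
a bounded number of cone points and mirrors. Here we use that only boundedly many mirrors meet $F_0$.

Now let $1\le j\le J-C-1$. If $F_j$ were disconnected, a loop in $D_{j+1}$ would cross one of its components
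exactly once, contrary to (a). So $F_j$ is a circle or an arc.
Consider the surface between $F_j$ and $F_{j+1}$.
A handle, a cross-cap, or a boundary circle disjoint from $F_j\cup F_{j+1}$
would give a loop crossed once by a curve as in (a).
The same would happen if $F_j$ were an arc and $F_{j+1}$ lay on another boundary circle.
In that case, use a curve from the free part of the first circle to $F_J$.

Thus, if $F_j$ is an arc, then so is $F_{j+1}$, and the surface between them is a strip.
If $F_j$ is a circle, the surface is an annulus.
The change from circles to arcs occurs at most once.
It remains to subdivide at this change, at the cone points, and at the ends of the mirrors.
\end{proof}

\begin{lemma}\label{noaxis}
Suppose that $B$ is a cylinder, or a strip between two mirrors, over $[t_1,t_2]$.
Then $\lambda(t_2)\lesssim(t_1/t_2)^{1/2}\lambda(t_1)$, and the number $n$ of corners over the interval
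satisfies $n\lesssim1+\int_{t_1}^{t_2}\eta\,dt/t$.
\end{lemma}

\begin{proof}
Integrate \eqref{KK2} between two of the curves $F_j$, and use the Gauss--Bonnet theorem for orbifolds.
The boundary terms are bounded, and each corner lowers the Euler characteristic by at least $1/4$. Hence
\[
n+\int|G^{-1}dG|^2\,dA\lesssim1+\int_{t_1}^{t_2}\eta\,\frac{dt}{t}.
\]
At each scale, $r|G^{-1}dG|$ is bounded in $C^{1/2}$.
For any $\theta>0$, its supremum on an annulus is therefore at most
$\theta+C_\theta\int|G^{-1}dG|^2dA$, the integral being taken over a slightly larger annulus.
Choose $\theta$ small and then $\ve$ small, and sum over the dyadic scales.
We find that lengths in the torus grow by a factor $\lesssim(t_2/t_1)^{1/2}$.
\end{proof}

Next we treat strips with an axis. The number $\alpha$ in the proof plays the role of
the rotation angle of a short loop in \cite{PT,Mn}.

\begin{lemma}[Key Lemma]\label{axis}
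Suppose that $B$ is a strip as in Lemma \ref{shape} over $[t_1,t_2]$, and that one side is an axis.
Then $\lambda(t_2)\lesssim\lambda(t_1)$.
\end{lemma}

\begin{proof}
The lattice is constant over the strip. Let $v_1$ be the class of the axis.
Let $v_2$ be the class of the other side if that is an axis, and let $v_2=\sigma v_1$ if it is a mirror.
We evaluate $G$ along a curve in the middle of the strip, parametrized by the scale $t$ with bounded speed.
There $|v_1|\approx|v_2|\approx t$.

Put $\mu(t)=V(t)/t^4$, which is non-increasing, and let $d$ be the integer $|\det(v_1,v_2)|$.
By \eqref{lam}, $|v_1\wedge v_2|\approx d\mu(t)t^2$.

\smallskip
\emph{Claim.} If $\ve$ is small, there are $\delta>0$ and $\Lambda>1$ such that
$\mu(\Lambda t)\le(1-\delta)\mu(t)$ whenever $d\mu(t)\le\delta$ and $[t,\Lambda t]\subset[t_1,t_2]$.

\smallskip
Otherwise, take counterexamples with $\ve,\delta\to0$ and $\Lambda\to\infty$, and rescale by $(\sqrt\Lambda\,t)^{-1}$.
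The limit is a cone in $\Omega_2$ whose renormalized measure gives mass $s^4$ to the ball of radius $s$
about the vertex. In harmonic coordinates on the local covers, the metrics $g$ subconverge in $C^1$,
and weakly in $W^{2,q}$ for all finite $q$.
The limit metric has $\Ric\ge0$ almost everywhere and is invariant under a two-dimensional abelian Lie algebra.

The volume identity forces equality in $\Delta r\le3/r$.
So $f=r^2/2$ satisfies $\Delta f=4$ and $|\nabla f|^2=2f$, and Bochner's formula gives $\nabla^2f=g$.
The limit is thus locally a Riemannian cone.
Its level set $r=1$ has a metric $dx^2+G_0(x)$ with $\Ric\ge2$, where $x$ runs over a compact interval
joining the two sides.

The classes $v_1,v_2$ converge to non-zero Killing fields, which are proportional since $d\mu\to0$.
Let $\xi\ne0$ be a linear form on the Lie algebra which annihilates both.
It defines an invariant closed and co-closed $1$-form on the level set.
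This form extends across an axis, and across a mirror up to sign.
Integrating Bochner's formula over the interval produces no boundary terms, so
\[
0=\int\bigl(|\nabla\xi|^2+\Ric(\xi,\xi)\bigr)\sqrt{\det G_0}\,dx>0 .
\]
This contradiction proves the claim.

\smallskip
Since $\mu$ is monotone, it suffices to treat the cases $d\mu\ge\delta$ and $d\mu\le\delta$ separately.
In the first case, $v_1/t$ and $v_2/t$ form a uniformly non-degenerate basis.
Then $t|\xi|\approx|\xi(v_1)|+|\xi(v_2)|$ for every $\xi$, so $\lambda$ is constant up to a bounded factor.

In the second case, complete $v_1$ to a basis $v_1,u$ of the lattice.
Write $u=\alpha(t)v_1+u^\perp$ with $u^\perp\perp v_1$. Then $|u^\perp|=w/|v_1|\approx t\mu$, and
\[
\Bigl|\frac{d\alpha}{dt}\Bigr|=\frac{|G'(u^\perp,v_1)|}{|v_1|^2}\lesssim\frac{\mu(t)}{t}.
\]
By the claim, $\mu$ decays geometrically, so $|\alpha(t_2)-\alpha(t_1)|\lesssim\mu(t_1)$. For every $\xi$,
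\[
t|\xi|_t\approx|\xi(v_1)|+\frac{|\xi(u)-\alpha(t)\xi(v_1)|}{\mu(t)} .
\]
As $\mu(t_2)\le\mu(t_1)$, it follows that $t_1|\xi|_{t_1}\lesssim t_2|\xi|_{t_2}$. Now use \eqref{lam}.
\end{proof}

In the next two theorems $M$ need not be orientable.

\begin{theorem}[Dimension Theorem]\label{dim}
If $M$ satisfies \eqref{H}, then $\Omega=\Omega_k$ for some $k$.
\end{theorem}

\begin{proof}
The orientation cover also satisfies \eqref{H}, and the cones of $M$ are finite quotients of its cones.
So we may assume that $M$ is oriented. By Section 2 and Proposition \ref{one}, we may also assume that
$\Omega_4=\Omega_1=\emptyset$.

If $\emptyset\ne\Omega_2\ne\Omega$, take an exit sequence for $\Omega_2$.
Lemmas \ref{shape}, \ref{noaxis} and \ref{axis} give $\lambda(b_i)\lesssim\lambda(a_i)\to0$.
Every limit of $b_i^{-1}M$ then lies in $\Omega_2$, which is a contradiction.
\end{proof}

\begin{theorem}\label{two}
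If $\Omega=\Omega_2$, then the end of $M$ is diffeomorphic to $N\times[0,\infty)$ for a closed $3$-manifold $N$.
\end{theorem}

\begin{proof}
Here we have a range $[a,\infty)$, and $\lambda(t)\to0$. First let $M$ be oriented.
By Lemma \ref{shape}, $B$ is eventually a cylinder or a strip, without cone points.

The strip cannot lie between an axis and a mirror.
Indeed, the primitive eigenvectors $c_\pm$ of $\sigma$ are orthogonal along the mirror,
and they span a sublattice of index at most two. So $|c_\pm|\lesssim t\lambda(t)=o(t)$ there.
But $2v_1$ is a fixed integral combination of $c_\pm$, and $|v_1|\approx t$.

If both sides are mirrors, then $\lambda(t)=O(t^{-1/2})$ by Lemma \ref{noaxis}.
Hence $\int^\infty\eta\,dt/t<\infty$, and the same lemma shows that there are only finitely many corners.

In all cases, $B$ with its stratification is eventually the product of a circle or an interval with a half-line.
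So $M$ has a proper smooth invariant function without critical points near infinity, and the end is a product.

If $M$ is not orientable, lift the structure of $M$ to the orientation cover and apply the above.
An involution of the end of a cylinder or a strip is conjugate to a product involution,
so the orbit space of $M$ is again eventually a product.
\end{proof}

\section{Cubic Growth Theorem}

In this section $\Omega=\Omega_3$, and $M$ is oriented until the last proof.
Outside a compact set, $M$ is Seifert fibered over a $3$-orbifold $B$.
Its local groups are cyclic groups of rotations, so the underlying space of $B$ is a manifold.

Let $Z$ generate the circles, with period one. It is defined up to sign, and $w=|Z|_{g'}$.
On $A(t)$ we have
\[
w\approx\omega(t):=V(t)/t^3 .
\]
The function $\omega(t)/t$ is non-increasing and tends to zero, and $\eta\lesssim(\omega(t)/t)^{1/6}$.
Our aim is to show that $\omega\approx1$.

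\subsection{A Comparison of Jacobians}

Let $D$ be a large compact invariant domain with smooth boundary.
Let $s$ be the $g'$-distance from $D$, so that $s/r\to1$, and let $J$ be the Jacobian of the normal exponential map.

\begin{lemma}\label{jac}
Along a normal geodesic put $\psi=J/(s^2w^2)$.
If $s_1\le s_2$ are large and do not exceed the cut distance, then
\[
\psi(s_2)\lesssim\psi(s_1)\exp\Bigl(C\int_{s_1}^{s_2}\eta\,\frac{ds}{s}\Bigr).
\]
Consequently,
\begin{equation}\label{low}
\omega(t_2)\gtrsim\omega(t_1)\exp\Bigl(-C\int_{t_1}^{t_2}\eta\,\frac{dt}{t}\Bigr)\qquad(t_1\le t_2).
\end{equation}
\end{lemma}

\begin{proof}
Put $H=sJ'/J$ and $q=sw'/w$. As $Z$ commutes with $\nabla s$, we have $s\nabla^2s(Z,Z)=qw^2$.
Hence $s^2|\nabla^2s|^2\ge q^2+\frac12(H-q)^2$, and the Riccati equation gives
\[
sH'\le H-q^2-\tfrac12(H-q)^2+C\eta .
\]
Since $s(\log\psi)'=H-2-2q$, we obtain
\[
s\,(\log\psi+H)'\le-q^2-\tfrac12(H-q-2)^2+C\eta\le C\eta .
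\]
The Riccati inequality also shows that $H\le C$, and that $H(s)\ge-C$ if the geodesic minimizes up to $2s$.
This proves the first assertion when $2s_2$ is at most the cut distance.
In general, use $s(\log\psi)'\le C$ on the last dyadic interval.

Now integrate $\psi$ over those geodesics which still minimize at distance $s$.
The result is the integral of $s^{-2}w^{-2}$ over the level set.
Its average over $s\in[t,4t]$ is $\approx1/\omega(t)$, and \eqref{low} follows.
\end{proof}

Since $\eta\to0$, for each $\delta>0$ we have
\begin{equation}\label{slow}
\omega(t_2)\ge c_\delta\,(t_1/t_2)^{\delta}\,\omega(t_1)\qquad(1\le t_1\le t_2).
\end{equation}

\subsection{Spheres in the Orbit Space}

We use level sets of harmonic functions as in Stern \cite{St} and Munteanu--Wang \cite{MW}.
We also use Milnor's theorem \cite{Mi} that finitely generated subgroups of $\pi_1(M)$ have polynomial growth.
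It implies that $\pi_1(M)$ maps neither onto a free group of rank two
nor onto a free product of three non-trivial groups.

\begin{lemma}\label{sphere}
For every large $t$, the image of $A(t,Ct)$ in $B$ contains a two-sided sphere or projective plane
which separates the image of $\partial D$ from infinity.
\end{lemma}

\begin{proof}
Put $\hat g=w\,g_B$ and $\rho(t)=t\sqrt{\omega(t)}$. By \eqref{KK3},
\[
\Scal_{\hat g}=w^{-1}\Bigl(\Scal_B-\frac{2\Delta w}{w}+\frac32|\nabla\log w|^2\Bigr)\ge-\frac{C\eta}{\rho^2}.
\]
The image of $A(t)$ has bounded geometry at size $\rho(t)$, and $\rho$ grows geometrically by \eqref{slow}.
Together with Lemma \ref{conn}, this shows that the image has capacity $\approx\rho(t)$.
Let $u$ be the $\hat g$-harmonic function which equals $1$ on the inner boundary and tends to $0$ at infinity.
The Harnack inequality and the Schauder estimates give $u\approx\rho^{-1}$ and $|\nabla u|\lesssim\rho^{-2}$.

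For small regular values $\tau$, the level $\Sigma_\tau=\{u=\tau\}$ is connected.
Indeed, by the maximum principle, each component of $\{u>\tau\}$ reaches the inner boundary,
and each component of $\{u<\tau\}$ is unbounded.
If $\Sigma_\tau$ is disconnected, Lemma \ref{conn} therefore gives a loop, in an annulus of bounded ratio,
which crosses one component exactly once.
Two such levels at very different scales would give a surjection of $\pi_1(M)$ onto a free group of rank two.

Suppose that $\chi(\Sigma_\tau)\le0$ for all regular $\tau$ with $\log\tau$ in an interval of length $L$.
Then $\int_{\Sigma_\tau}K_\Sigma\le0$, since cone points only lower this integral.
Bochner's formula and the Gauss equation give
\[
\Delta|\nabla u|=\frac{|\nabla^2u|^2+(\Scal_{\hat g}-2K_\Sigma)|\nabla u|^2}{2|\nabla u|},
\]
and harmonicity gives $|\nabla^2u|^2\ge\frac32|\nabla|\nabla u||^2$.
Put $m(\tau)=\int_{\Sigma_\tau}|\nabla u|^2$, so that $m'=\int_{\Sigma_\tau}\partial_\nu|\nabla u|$.
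By the coarea formula and the Cauchy--Schwarz inequality,
\[
m''\ge\frac34\frac{(m')^2}{m}-E\ge\frac{3m'}{\tau}-\frac{3m}{\tau^2}-E,
\qquad E=\frac{C\eta}{\rho^2}\operatorname{area}(\Sigma_\tau).
\]
This holds in the sense of distributions, critical values being handled as in \cite{St,MW}.
In terms of $y=m/\tau^2$ and $x=\log\tau$, it reads
\begin{equation}\label{ode}
y_{xx}\ge y-E .
\end{equation}

The flux of $u$ is constant, so $m\lesssim\sup_{\Sigma_\tau}|\nabla u|\lesssim\tau^2$.
The region $\{\tau\le u\le2\tau\}$ has volume $\lesssim\tau^{-3}$, and the energy of $u$ in it is $\approx\tau$.
By H\"older's inequality, $\int_\tau^{2\tau}m=\int|\nabla u|^3\gtrsim\tau^3$.
Thus $y\le C$, while the average of $y$ over each unit interval is at least $c$.
By the coarea formula, the corresponding averages of $E$ tend to zero with $\tau$.

Test \eqref{ode} against a cut-off function on our interval which equals $1$ on its middle third
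and has second derivative $O(L^{-2})$. This gives $cL\le C/L+o(1)L$, so $L$ is bounded.
\end{proof}

\begin{lemma}\label{form}
The end of $M$, or a connected double cover of it, carries a global choice of $Z$ and a $1$-form $\theta$ with
\[
\theta(Z)=1,\qquad |\theta|\lesssim1/\omega(r),\qquad |d\theta|+r|\nabla d\theta|\lesssim r^{-2}.
\]
The annuli of this cover are again connected within a bounded ratio.
\end{lemma}

\begin{proof}
Take surfaces $\Sigma_j$ from Lemma \ref{sphere} at the scales $C_1^j$, with $C_1$ large.
Let $P_j$ be the $3$-manifold between $\Sigma_j$ and $\Sigma_{j+1}$.
The group $\pi_1(M)$ maps onto the free product of the quotients of the groups $\pi_1(P_j)$
by the normal closures of their boundary groups.
After discarding finitely many pieces, all these quotients are trivial.

Since $\chi(\partial P_j)$ is even, the $\Sigma_j$ are all spheres or all projective planes.
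In the first case the $P_j$ are simply connected.
In the second case $b_1(P_j)=0$ and $\chi(P_j)=1$, so $b_2(P_j)=0$. The orientation cover $\tilde P_j$ then has
\[
H^1(\tilde P_j;\R)=H^1(P_j;\R)\oplus H_2(P_j,\partial P_j;\R)=0,
\]
and we pass to this cover. In either case, the pieces are now oriented, are bounded by two spheres, and have $b_1=0$.
Hence the circles are coherently oriented.
By duality, a closed $2$-form on a union of consecutive pieces is exact if its integral over one sphere vanishes.
The connectedness of the spheres gives the last assertion of the lemma.

Let $\theta_0$ be the connection form of $h_*$, and let $F=d\theta_0$.
Then $|\theta_0|\lesssim1/\omega$ and $|F|\lesssim1/(r\omega)$, with corresponding bounds on derivatives.
By Stokes' theorem, $e=\int_{\Sigma_j}F$ does not depend on $j$.
Choose a path to infinity in the regular part of $B$ which has a tubular neighborhood of radius $\approx r$.
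Let $\beta$ be $e$ times a Thom form of that neighborhood. Then $|\beta|+r|\nabla\beta|\lesssim r^{-2}$.

The form $F-\beta$ is exact.
By bounded geometry, it has primitives $\alpha_j$ with $|\alpha_j|\lesssim1/\omega$ on annular domains
of bounded ratio, which we choose so that consecutive ones overlap in several whole pieces.
In the middle of each overlap, $\alpha_j-\alpha_{j+1}=df_j$ with $|f_j|\lesssim r/\omega$.
Cutting off the functions $f_j$ yields a global primitive $\alpha$ with $|\alpha|\lesssim1/\omega$.
Put $\theta=\theta_0-\alpha$. Then $d\theta=\beta$.
\end{proof}

\subsection{The Length of the Fibers}

\begin{lemma}\label{bounded}
The function $\omega$ is bounded above.
\end{lemma}

\begin{proof}
Here we use the original metric $g$. Cap off the end in Lemma \ref{form} by a compact manifold,
and extend $g$ and $\theta$ smoothly.
The resulting complete manifold has $\Ric\ge0$ outside a compact set $X$.
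Its annuli are connected within a bounded ratio, and $\vol B_{r(x)/2}(x)\approx V(r(x))$ for distant points $x$.
By Grigor'yan and Saloff-Coste \cite[Section 5]{GSC}, these conditions imply the parabolic Harnack inequality.
In particular, the mean value inequality and the elliptic Harnack inequality hold, and the Green function satisfies
\[
\mathcal G(x,y)\approx\int_{d(x,y)}^\infty\frac{s\,ds}{\vol B_s(x)} .
\]
Put $\Phi(x)=\int\mathcal G(x,y)(1+r(y))^{-3}dy$.
Summing over dyadic annuli and using \eqref{slow}, we find on $A(t)$ that
\begin{equation}\label{Phi}
\Phi\lesssim\frac{1}{t\,\omega(t)}\sum_{1\le2^j\le t}\omega(2^j)\le C_\delta\,t^{\delta-1}
\qquad\text{for each }\delta>0.
\end{equation}

Let $D_R$ be a smooth domain between the balls of radii $R$ and $2R$.
Let $\theta_R$ minimize the $L^2(D_R)$-norm among the forms $\theta+df$.
Then $d^*\theta_R=0$ and $d\theta_R=d\theta$.
Since $\omega(s)\ge\omega(R)s/R$ for $s\le R$,
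\[
\frac1{V(R)}\int_{D_R}|\theta_R|^2\le\frac1{V(R)}\int_{D_R}|\theta|^2\lesssim\frac1{\omega(R)^2}.
\]
Put $n_R=\sup_X|\theta_R|$. Bochner's formula gives
$\Delta|\theta_R|\ge-C(1+n_R)(1+r)^{-3}$.
So $|\theta_R|-C(1+n_R)\Phi$ is subharmonic, and the mean value inequality yields
\begin{equation}\label{mv}
|\theta_R|\lesssim\frac1{\omega(R)}+(1+n_R)\Phi\qquad\text{on }\{r\le R/2\}.
\end{equation}

Suppose that $\omega(R)\to\infty$ along a sequence.
If $n_R\to\infty$ along a subsequence, then $\theta_R/n_R$ subconverges locally smoothly to $df$,
where $f$ is a non-constant harmonic function.
By \eqref{Phi} and \eqref{mv}, $|f|=O(r^\delta)$ for every $\delta>0$.
This contradicts the H\"older estimate which follows from the Harnack inequality. So $n_R$ is bounded.

The integral of $\theta_R$ over a principal orbit is $1$.
Fix $t$ and let $R\to\infty$ in \eqref{mv}. By \eqref{Phi},
\[
1\lesssim\omega(t)\sup_{A(t)}\Phi\lesssim\frac1t\sum_{1\le2^j\le t}\omega(2^j).
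\]
The right side tends to zero as $t\to\infty$, because $\omega(t)=o(t)$. This is a contradiction.
\end{proof}

\begin{theorem}[Cubic Growth Theorem]\label{cubic}
If $M$ satisfies \eqref{H} and $\Omega=\Omega_3$, then $V(t)\approx t^3$ for large $t$,
and each asymptotic cone is covered by the rays from its vertex.
\end{theorem}

\begin{proof}
Both assertions descend from the orientation cover, so let $M$ be oriented.
By Lemma \ref{bounded}, $\eta\lesssim t^{-1/6}$, and hence $\int^\infty\eta\,dt/t<\infty$.
Lemma \ref{jac} now gives $\omega\approx1$.
It also gives $J\lesssim s^2$ for large $s$, along every normal geodesic from $\partial D$ up to its cut point.

Consider the points with $t\le s\le2t$ which do not lie on a $g'$-ray from $D$.
Their volume is at most $Ct^3$ times the measure of the set of points of $\partial D$
whose cut distance lies in $[t,\infty)$. That measure tends to zero, so the volume is $o(t^3)$.

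On the other hand, a ball of radius $\delta t$ centered in $A(t)$ has volume $\gtrsim\delta^4t^3$,
by the Bishop--Gromov inequality.
Hence every point of $A(t)$ is within $o(t)$ of such a ray.
Since $|g'-g|_g\to0$ at infinity, these rays converge in every asymptotic cone to rays from the vertex.
\end{proof}

\section{Application of Main Theorem}

\begin{theorem}\label{milnor}
If $M$ satisfies \eqref{H}, then $\pi_1(M)$ is finitely presented,
and the integral homology of $M$ is finitely generated.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, $M$ is homotopy equivalent to a compact smooth manifold with boundary,
hence to a finite complex.
\end{proof}

In particular, the four-dimensional manifold of Wu and Yan \cite{WY} carries no complete metric satisfying \eqref{H},
although each of the two conditions in \eqref{H} can be met on it separately.

We end by showing that the decay rate in Main Theorem is optimal.

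\begin{example}\label{sharp}
Let $\phi\ge1$ be any function with $\phi(t)\to\infty$ as $t\to\infty$.
Take points $x_j$ on a half-line from the origin in $\R^3$, with $R_j=|x_j|$ and $R_{j+1}\ge10R_j$. Put
\[
W(x)=\sum_{j\ge1}\frac1{2|x-x_j|}.
\]
The Gibbons--Hawking metric $W\,dx^2+W^{-1}\vartheta^2$, where $d\vartheta=*dW$,
is complete and Ricci-flat, and its second Betti number is infinite \cite{AKL}.

Consider a shell $|x|\approx R$ with $R_N/2\le R\le R_{N+1}/2$.
The rescaled potential $RW(Rx)$ has at most one pole near the unit shell.
It is bounded below there, and its regular part is bounded in terms of $N$ alone.
The metric over the shell is $R$ times the metric of the rescaled potential, so $|K|\le C_N/R$.
We also have $cR\le r^2\le C_NR$ there.

Thus $r^2|K|\le C_N^2$ over these shells, where $c$ and $C_N$ do not depend on the choice of the sequence $(R_j)$.
Choose each $R_N$ so large that $\phi(t)\ge C_N^2$ for $t^2\ge cR_N/2$. Then
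\[
\Ric=0,\qquad |K|\le C\,\frac{\phi(r)}{r^2},
\]
and the manifold has infinite topological type.
\end{example}

\end{document}
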